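# Linear relation between rank and bias of polynomials in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A theorem of Green–Tao and Kaufman–Lovett says that a biased polynomial over $\mathbb F_p$ is a function of boundedly many polynomials of lower degree. We prove it with the optimal bound for every prime $p$: up to terms of lower degree, a polynomial of degree $k$ and bias $p^{-t}$ is a sum of $O_k(t)$ products. For $p>k$ this follows from the equivalence of partition and analytic rank. For $p\le k$, and in particular over $\mathbb F_2$, that deduction fails.

Our proof shows that the relations among tensors of low partition rank form an acyclic complex, with linear bounds, and applies Smith theory to this complex. The outcome is a structure theorem for symmetric tensors of low partition rank in every positive characteristic.

## 1. Introduction

When a system of polynomial equations over a finite field has the wrong number of solutions, one expects an algebraic reason: some combination of the equations should be a short sum of products. Estimates of this kind go back to Schmidt [Sch85], with constants depending on the number of variables. Moshkovitz and Zhu [MZ22] describe the ideal statement as an instance of Stillman uniformity. For a system of degree $k$ and rank $r$, the error term should be $|\mathbb F|^{-\Omega_k(r)}$, however many variables there are. As they note, this is a question about tensors when the characteristic exceeds $k$, but in low characteristic it is stronger than its tensor counterpart. The latter case includes $\mathbb F_2$, the field of most interest in coding theory and complexity, and it is the subject of this paper.

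We begin with the definitions. A *polynomial* is a function $P\colon\mathbb F_p^n\to\mathbb F_p$. Its degree is that of its reduced representative, in which all exponents are less than $p$. Its *bias* is $\operatorname{bias}(P)=|\mathbb E_x e^{2\pi iP(x)/p}|$. If $P$ has degree $k\ge2$, its *rank* $\operatorname{rk}(P)$ is the least $r$ for which there is an identity of functions
$$P=A_1B_1+\dots+A_rB_r+R,$$
with $A_i,B_i$ nonconstant, $\deg A_i+\deg B_i=k$ and $\deg R<k$. For $p>k$ this is the Schmidt rank, or strength, of the top-degree part of $P$.

A *$k$-tensor* is a $k$-linear form $T$ over a finite field $\mathbb F$. Its *partition rank* $\operatorname{PR}(T)$ is the least number of reducible $k$-tensors with sum $T$. Its *analytic rank* is
$$\operatorname{AR}(T)=-\log_{|\mathbb F|}\Pr[T(x_1,\dots,x_{k-1},-)=0].$$
A polynomial of degree $k$ determines a symmetric $k$-tensor, its *polarization* $P^\circ(h_1,\dots,h_k)=\Delta_{h_1}\cdots\Delta_{h_k}P$, where $\Delta_hP(x)=P(x+h)-P(x)$.

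Green and Tao [GT09] bounded rank in terms of bias when $p>k$, and Kaufman and Lovett [KL08] showed for all $p$ that a biased polynomial is a function of boundedly many polynomials of lower degree. Both proofs use regularity lemmas and give Ackermann-type bounds. Haramaty and Shpilka [HS10] obtained much better bounds in degrees 3 and 4.

For $p>k$, later progress came through tensors. The Cauchy–Schwarz inequality bounds $\operatorname{AR}(P^\circ)$ in terms of the bias, and dividing $P^\circ(x,\dots,x)$ by $k!$ gives $\operatorname{rk}(P)\le\operatorname{PR}(P^\circ)$. Milićević [Mil19] and Janzer [Jan20] bounded $\operatorname{PR}$ polynomially in $\operatorname{AR}$. Cohen and Moshkovitz [CM23] obtained a linear bound over large fields, and Moshkovitz and Zhu [MZ22] a quasi-linear bound over all finite fields. Recently Chen and Ye [CY26] removed the remaining logarithm.

For $p\le k$, no function of $\operatorname{PR}(P^\circ)$ bounds $\operatorname{rk}(P)$ in general. The elementary symmetric quartic over $\mathbb F_2$ has $\operatorname{PR}(P^\circ)\le3$, yet its correlation with cubics tends to zero [GT09, LMS11], so its rank is unbounded. For general $k\ge p$, the only bounds we know of in the literature still come from regularity lemmas. Our main result is the following.

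**Theorem 1.** *For every prime $p$ and every polynomial $P$ of degree $k\ge2$ over $\mathbb F_p$,*
$$\operatorname{rk}(P)\le O_k\big(\log_p(1/\operatorname{bias}(P))\big).$$

By Corollary 1.2 below, this is optimal up to the constant.

*Remark.* Over a non-prime field, Theorem 1 applies to the polynomials $\operatorname{Tr}(cP)$, viewed over the prime field. Rank over the larger field cannot be used in general. The cubic $\sum_{i\le n}x_i^3$ over $\mathbb F_4$ has strength at least $n/2$ but takes only the values $0$ and $1$.

### 1.1. Applications

Give constants rank $0$ and polynomials of degree one rank $\infty$. The rank of a tuple is the least rank of a nontrivial linear combination of its members. The first application is the equidistribution estimate described above.

**Corollary 1.1.** *Let $P=(P_1,\dots,P_m)$ be a tuple of polynomials of degree at most $k$ over $\mathbb F_p$, of rank $r$. For every $y\in\mathbb F_p^m$,*
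$$\big|\Pr_x[P(x)=y]-p^{-m}\big|\le p^{-\Omega_k(r)}.$$

The second determines how well a polynomial correlates with those of lower degree, and makes the worst-case to average-case reduction of [KL08] linear.

**Corollary 1.2.** *If $P$ has degree $k\ge2$, then*
$$\max_{\deg R<k}\operatorname{bias}(P-R)=p^{-\Theta_k(\operatorname{rk}P)}.$$
*If $e^{2\pi iP/p}$ has correlation at least $p^{-t}$ with a $1$-bounded function of $s$ polynomials of lower degree, then $\operatorname{rk}(P)=O_k(s+t)$.*

A *nonclassical polynomial* of degree at most $k$ is a function $F\colon\mathbb F_p^n\to\mathbb R/\mathbb Z$ whose $(k+1)$-fold differences vanish. The third application is the inverse theorem for polynomials of Tao and Ziegler [TZ12], with a linear bound.

**Corollary 1.3.** *Let $F$ be a nonclassical polynomial of degree at most $k$, where $k\ge2$, whose Gowers norm satisfies $\|e^{2\pi iF}\|_{U^k}\ge p^{-t}$. Then $F$ is a function of $O_k(t+1)$ nonclassical polynomials of degree less than $k$.*

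### Relations among low-rank tensors

Let $X$ be a set of $k$ *slots*, with a finite-dimensional vector space $V_i$ for each $i\in X$. For $S\subseteq X$, let $M_S=\bigotimes_{i\in S}V_i^*$. For $T\in M_X$ and $K\subseteq X$, let $U_K(T)$ be the smallest subspace of $M_K$ with $T\in U_K(T)\otimes M_{X\setminus K}$. Its dimension $\operatorname{rk}_K(T)$ is the rank of $T$ viewed as a matrix. A partition rank decomposition is an expression $T=\sum_KT_K$, over nonempty proper subsets $K$, in which each $\operatorname{rk}_K(T_K)$ is small. We need to understand how unique such an expression is.

A family of sets is *laminar* if any two of its members are nested or disjoint. Let $\Delta(X)$ be the simplicial complex of laminar families of nonempty proper subsets of $X$. For a chain $c=\sum_\tau T_\tau[\tau]$ with coefficients in $M_X$, put
$$\|c\|=\max_\tau\max_{K\in\tau}\operatorname{rk}_K(T_\tau).$$
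We use the augmented boundary, so a $0$-cycle is a relation $\sum_KT_K=0$.

**Theorem 2.** *Over every finite field, every cycle $c$ of dimension at least $0$ on $\Delta(X)$ is the boundary of a chain $b$ with $\|b\|\le O_k(\|c\|)$.*

In dimension zero, this says that two decompositions of a tensor differ by moving terms between nested or disjoint sets on both of which they have low rank. Karam [Kar23] studied the corresponding question for slice rank.

### Proof overview

Symmetric tensors $a,b$ of orders $e,e'$ have a symmetric product, and each has divided powers:
$$ab=\sum_{\substack{K\subseteq[e+e']\\|K|=e}}a(x_K)\,b(x_{K^c}),\qquad \gamma_m(a)=\sum_{\{K_1,\dots,K_m\}}a(x_{K_1})\cdots a(x_{K_m}).$$
The second sum runs over the unordered partitions of $[me]$ into sets of size $e$.

**Theorem 3.** *Every symmetric $k$-tensor $T$ over $\mathbb F_p$, with $k\ge2$, can be written as*
$$T=\sum_{i=1}^sa_ib_i+\gamma_p(\alpha),\qquad s\le O_k(\operatorname{PR}(T)),$$
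*where $a_i,b_i,\alpha$ are symmetric tensors of positive order, and the last term occurs only if $p\mid k$.*

Tao and Ziegler [TZ12] proved a qualitative statement of this type for polarizations of polynomials. For $p>k$, one simply averages a decomposition over the symmetric group. In low characteristic there is no general substitute for averaging, as Milićević's approximately symmetric forms show [Mil23].

We instead regard Theorem 2 as a resolution of the space of low-rank tensors by permutation modules, and prove that it stays exact on taking invariants. To do so we examine the part fixed by each $p$-subgroup. This involves Theorem 2 for fewer slots, together with a poset of partitions whose homology is controlled by the Frattini quotient of the subgroup.

Theorem 1 then requires removing the term $\gamma_p(\alpha)$. We trade it for a nonclassical polynomial of lower degree and apply Theorem 3 again. After boundedly many steps nothing remains.

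The proof of Theorem 2 takes two ideas from earlier work. Expanding at a suitably generic point of a multilinear variety is the method of [CM23, MZ22]. Accepting a remainder and halving it repeatedly is the strategy of [MZ26, CY26]. The only deep result we quote is the theorem of Chen and Ye.

### Outline

Section 2 contains preliminaries, and Section 3 illustrates the last step of the proof for quartics over $\mathbb F_2$. Section 4 constructs the points at which we expand. Sections 5 and 6 prove Theorems 2 and 3. Section 7 proves Theorem 1 and its corollaries.

## 2. Preliminaries

Unless stated otherwise, implied constants depend only on $k$.

### 2.1. Tensors and ideals

Make $\mathcal M=\bigoplus_{S\subseteq X}M_S$ into a commutative algebra by multiplying forms on disjoint sets of slots, and declaring all other products to be zero. A *form* is an element of some $M_S$ with $S\ne\emptyset$. All ideals of $\mathcal M$ are generated by forms.

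Put $V=\bigoplus_iV_i$. A point $y\in V\otimes\mathcal M$ has components $y_{i,S}\in V_i\otimes M_S$, and any form can be evaluated at $y$ to give an element of $\mathcal M$. Let $x$ be the tautological point, whose only nonzero components are the identities $x_{i,\{i\}}\in V_i\otimes V_i^*$.

**Theorem 2.1** ([CY26, Theorem 1.1]). *For every $k$-tensor $T$ over every finite field, with $k\ge2$, we have $\operatorname{PR}(T)\le O_k(\operatorname{AR}(T))$.*

**Corollary 2.2.** *If the common zeros of $u_1,\dots,u_r\in M_S$ have density at least $|\mathbb F|^{-t}$, then the $u_j$ lie in an ideal with $O(t)$ generators.*

*Proof.* The tensor $\sum_jz_ju_j$ has analytic rank at most $t$. In each term of a shortest decomposition, take the factor that does not involve $z$. ∎

### 2.2. Chains

Let $\Delta$ be a simplicial complex, $M$ a vector space, and $R_v\subseteq M$ a subspace for each vertex $v$. Put $R_\sigma=\bigcap_{v\in\sigma}R_v$ and $R_\emptyset=M$. Then
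$$C(\Delta,R)=\bigoplus_\sigma R_\sigma[\sigma]$$
is a subcomplex of the augmented chain complex with coefficients in $M$. We write $v*c$ for the cone on a chain, so that $\partial(v*c)=c-v*\partial c$.

The barycentric version of this complex has a summand $R_{\sigma_j}$ for each flag of nonempty simplices $\sigma_0\subsetneq\dots\subsetneq\sigma_j$. It has the same homology. Indeed, the usual subdivision maps and homotopies are carried by closed simplices, so they respect the coefficient spaces.

### 2.3. Divided powers

Let $\widetilde\Gamma\subseteq\mathbb Q_p[x_1,\dots,x_n]$ be the $\mathbb Z_p$-span of the monomials $x^m/m!$. Sending a homogeneous $f$ of degree $k$ to $\partial_{v_1}\cdots\partial_{v_k}f$ identifies $\Gamma=\widetilde\Gamma/p\widetilde\Gamma$ with the algebra of symmetric tensors on $\mathbb F_p^n$. By the Leibniz rule, $f\mapsto f^m/m!$ corresponds to $\gamma_m$.

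Top-degree parts of polynomials lie in $\mathcal A=\mathbb F_p[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$. For homogeneous $\beta\in\mathcal A$, let $\operatorname{rk}(\beta)$ be the least number of products of two homogeneous elements of positive degree with sum $\beta$. The rank of a polynomial of degree at least two is the rank of its top-degree part.

Polarization is a ring homomorphism $\mathcal A\to\Gamma$, surjective in degrees less than $p$. Setting all $x_i^p$ to zero in $\mathbb Q_p[x]$ induces a ring homomorphism $\rho\colon\Gamma\to\mathcal A$ with $\rho(\beta^\circ)=\beta$.

For homogeneous $\alpha\in\mathcal A$ of positive degree, take a homogeneous lift $\tilde\alpha$ to $\mathbb Z_p[x]/(x_1^p,\dots,x_n^p)$ and let $\gamma(\alpha)\in\mathcal A$ be the reduction of $\tilde\alpha^p/p!$. This does not depend on the lift, and $\rho\gamma_p=\gamma\rho$. For $c\in\mathbb F_p$ and $\alpha,\alpha'$ of equal degree,
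$$\gamma(c\alpha)=c\gamma(\alpha),\qquad \operatorname{rk}\big(\gamma(\alpha+\alpha')-\gamma(\alpha)-\gamma(\alpha')\big)\le1,\qquad \operatorname{rk}\gamma(\alpha)\le\operatorname{rk}\alpha.\tag{1}$$
The second statement follows from the binomial theorem. For the third, $\gamma(ab)=a^p\gamma(b)=0$, so $\gamma(\sum a_ib_i)$ lies in the ideal generated by the $a_i$.

## 3. A Motivating Example: Quartics over $\mathbb F_2$

Nothing in this section is used later. Let $Q$ be a quadratic over $\mathbb F_2$, and let $\tilde Q$ be an integer lift, evaluated on $\{0,1\}^n$. The polynomial $\binom{\tilde Q}{2}\bmod2$ has degree at most four, and its polarization $\gamma_2(Q^\circ)$ has partition rank at most three. Theorem 3 says that this is the only phenomenon of its kind. Thus a quartic of bias $2^{-t}$ has the form
$$P=\sum_{i\le O(t)}A_iB_i+\binom{\tilde Q}{2}+R,\qquad\deg R\le3.$$

Now $\frac12\binom{\tilde Q}{2}=\tilde Q^2/4-\tilde Q/4$, and $\tilde Q^2/4\bmod1$ depends only on $Q$. A Fourier expansion in the values of $A_i$, $B_i$ and $Q$ gives a cubic $R'$ for which
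$$F=-\tilde Q/4+R'/2$$
satisfies $|\mathbb Ee^{2\pi iF}|\ge2^{-O(t)}$.

The function $F$ is a nonclassical cubic, so its third difference has partition rank $O(t)$. At $(h,h,y)$ this difference equals $Q^\circ(h,y)/2$, whatever $R'$ is. It follows that the matrix $Q^\circ$ has rank $O(t)$, and (1) gives $\operatorname{rk}(P)=O(t)$. In higher degrees $R'$ produces divided powers of its own, and Section 7 keeps track of them.

## 4. Almost Smooth Points

At a smooth point of a variety there is a formal retraction of the ambient space onto the variety. We need an approximate version, over a field whose size does not depend on the number of equations.

**Proposition 4.1.** *For every $k$ and $\varepsilon>0$ there is $q_0$ such that the following holds when $|\mathbb F|\ge q_0$. For any forms $u_1,\dots,u_r$, there are a common zero $a\in V$, a point $\pi\in V\otimes\mathcal M$, and ideals $H$ and $N$ with at most $2^kr$ and $\varepsilon r$ generators respectively, such that*
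$$\pi\equiv a+x\pmod H,\qquad u_j(\pi)\in N\quad\text{for all }j.$$

Write $q=|\mathbb F|$. For a common zero $a$, let $T_a\subseteq V$ be the kernel of the Jacobian of the $u_j$ at $a$. Let $J_m(a)$ be the set of common zeros in $V\otimes\mathbb F[t]/(t^m)$ that reduce to $a$.

**Lemma 4.2.** *If $q$ is sufficiently large in terms of $k$, $m$ and $\eta>0$, then some common zero $a$ satisfies*
$$\log_q|J_m(a)|\ge(m-1)\dim T_a-\eta r.$$

*Proof.* Take $X=[k]$ and put $n_i=\dim V_i$. The equations whose largest slot is $i$ read $L_i(x_1,\dots,x_{i-1})x_i=0$, for a matrix $L_i$ with at most $r$ rows. Choose integers $d_1,\dots,d_k\ge m$ and put $\kappa_i=\sum_{j<i}d_j$.

We construct a random curve $y(t)$ in the zero set. Given $y_{<i}=(y_1,\dots,y_{i-1})$, let $E_d$ be the space of vectors in $V_i[t]$ of degree less than $d$ that are killed by $L_i(y_{<i})$. Choose $y_i$ uniformly from $E_{d_i}$.

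Let $g_i$ be the rank of $L_i(y_{<i})$ over $\mathbb F(t)$. The entries of this matrix have degree at most $\kappa_i$, so
$$\dim E_d\ge dn_i-(d+\kappa_i)g_i.$$
Multiplication by $t$ embeds $E_d/E_{d-1}$ in $E_{d+1}/E_d$, so $\dim E_d$ is convex in $d$. The kernel of reduction modulo $t^m$ on $E_d$ is $t^mE_{d-m}$. Hence the image of $E_{d_i}$ has dimension at least
$$\frac m{d_i}\dim E_{d_i}\ge m(n_i-g_i)-\frac{m\kappa_ir}{d_i}.$$
Write $\mathsf H$ for entropy to base $q$. The chain rule, and the fact that conditioning reduces entropy, give
$$\mathsf H(y\bmod t^m)\ge m\sum_i\mathbb E(n_i-g_i)-mr\sum_i\frac{\kappa_i}{d_i}.$$

Put $a=y(0)$ and $f_i=\operatorname{rank}L_i(a_{<i})$. Since $a_i\in\ker L_i(a_{<i})$, we have $\mathsf H(a)\le\sum_i\mathbb E(n_i-f_i)$.

A nonzero $g_i\times g_i$ minor of $L_i(y_{<i})$ has degree at most $\kappa_ir$. It vanishes to order at least $\ell$ wherever the rank drops by $\ell$. The distribution of $y$ is invariant under translations of $t$, so $\mathbb E(g_i-f_i)\le\kappa_ir/q$. Therefore
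$$\mathsf H(y\bmod t^m\mid a)\ge(m-1)\,\mathbb E\sum_i(n_i-f_i)-mr\sum_i\kappa_i\Big(\frac1{d_i}+\frac1q\Big).$$
The left side is at most $\mathbb E\log_q|J_m(a)|$. The Jacobian is block triangular, so $\dim T_a\le\sum_i(n_i-f_i)$. Choosing $d_1,\dots,d_k$ and $q$ successively large enough proves the lemma. ∎

*Proof of Proposition 4.1.* Apply Lemma 4.2 with $m=1+\binom{k+1}2$ and with $\eta$ small. Choose $h_1,\dots,h_\ell$ among the $u_j$ whose differentials at $a$ form a basis of the row space of the Jacobian. Choose a complement $W$ to $T_a$ in $V$.

By the formal implicit function theorem, there is a unique $W$-valued power series $\psi(v)$ without constant term such that $\Pi(v)=a+v-\psi(v)$ satisfies $h_1(\Pi(v))=\dots=h_\ell(\Pi(v))=0$. By uniqueness, $\psi$ vanishes modulo the polynomials $h_i(a+v)$. Put $\pi=\Pi(x)$, and let $H$ be generated by the components of the $h_i(a+x)$. Then $\pi\equiv a+x\pmod H$.

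Let $v=\sum_{0<i<m}v_it^i$, with the $v_i\in V$ uniform and independent. Modulo $t^m$, the point $\Pi(v)$ is the unique solution of $h=0$ in the coset $a+v+tW[t]$. It is therefore uniform among the $q^{(m-1)\dim T_a}$ solutions above $a$. So all the $u_j(\Pi(v))$ vanish modulo $t^m$ with probability at least $q^{-\eta r}$.

Take independent copies $v_1',\dots,v_k'$ of $v_1,\dots,v_k$. By $k$ applications of Cauchy–Schwarz, with probability at least $q^{-2^k\eta r}$ the vanishing holds for all $2^k$ choices between $v_i$ and $v_i'$.

For nonempty $S\subseteq[k]$, let $u_{j,S}$ be the multilinear form on $V^S$ given by the coefficient of $\prod_{i\in S}t_i$ in $u_j(\Pi(\sum_it_iv_i))$. The coefficient of $t^{\sum_{i\in S}i}$ in $u_j(\Pi(v))$ is homogeneous when $v_i$ is given weight $i$. Its monomials that involve every $v_i$ with $i\in S$ are thus exactly those of $u_{j,S}$. Differencing in these variables shows that, on the event above, $u_{j,S}((v_i'-v_i)_{i\in S})=0$ for all $j$.

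By Corollary 2.2, all the $u_{j,S}$ lie in an ideal with $O(\eta r)$ generators. Restricting the $i$th slot from $V$ to $V_i$ turns them into the components of the $u_j(\pi)$, and turns this ideal into the required $N$. ∎

## 5. Low-Rank Cycles are Low-Rank Boundaries

We prove Theorem 2 by induction on $k$. The case $k=1$ is vacuous. Say that a chain $\sum T_\tau[\tau]$ *lies over* an ideal $N$ if both $U_K(T_\tau)$ and $U_{X\setminus K}(T_\tau)$ are contained in $N$ whenever $K\in\tau$. We first move a cycle so that it lies over a small ideal, and then reduce its norm.

### 5.1. Moving a cycle

**Lemma 5.1.** *Let $|\mathbb F|\ge q_0(k,\varepsilon)$. Every cycle $c$ of dimension at least $0$ can be written as $c'+\partial b$, where $\|c'\|,\|b\|=O(\|c\|)$ and $c'$ lies over an ideal with $O(\varepsilon\|c\|)$ generators.*

*Proof.* Write $c=\sum T_\tau[\tau]$. Call the members of $\tau$ and their complements the *sides* of $\tau$. Apply Proposition 4.1 to bases of the spaces $U_S(T_\tau)$, for all $\tau$ and all sides $S$ of $\tau$. Let $H_K$ be the span of the generators of $H$ that lie in $M_K$, and write
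$$a+x-\pi=\sum_{\emptyset\ne K\subseteq X}\psi^K,\qquad\psi^K\in V\otimes H_K\mathcal M.$$

For a map $\varphi\colon X\to X$, a tensor $T\in M_X$ and a point $y\in V\otimes\mathcal M$, define
$$T^\varphi(y)=T\big((y_{i,\varphi^{-1}(i)})_{i\in X}\big)\in M_X.$$
Then $\operatorname{rk}_{\varphi^{-1}(S)}T^\varphi(y)\le\operatorname{rk}_ST$ for every $S$. Also, $T^\varphi(a+x)$ equals $T$ if $\varphi$ is the identity, and is zero otherwise. Telescoping gives
$$T^\varphi(a+x)=T^\varphi(\pi)+\sum_KT^{\varphi,K},$$
where
$$T^{\varphi,K}=\sum_iT^\varphi(\pi_1,\dots,\pi_{i-1},\psi_i^K,a_{i+1}+x_{i+1},\dots,a_k+x_k).$$
The tensor $T^{\varphi,K}$ is linear in $T$ and satisfies $U_K(T^{\varphi,K})\subseteq H_K$. It vanishes unless $K$ lies in a fiber of $\varphi$.

Work temporarily in the full simplex whose vertices are all the subsets of $X$. Taking preimages under $\varphi$ induces a chain map $\varphi^*$, so
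$$c'=\sum_{\varphi,\tau}T_\tau^\varphi(\pi)\,\varphi^*[\tau]\qquad\text{and}\qquad c^{\varphi,K}=\sum_\tau T_\tau^{\varphi,K}\,\varphi^*[\tau]$$
are cycles. Since $c=c'+\sum c^{\varphi,K}$, we have $c=c'+\partial b$ with $b=\sum_{\varphi,K}K*c^{\varphi,K}$.

We check that $c'$ and $b$ are chains on $\Delta(X)$. Suppose that $\varphi^{-1}(S)=\emptyset$ for a side $S$ of $\tau$. In the formulas for $T_\tau^\varphi(\pi)$ and $T_\tau^{\varphi,K}$, each slot $i\in S$ then receives $a_i$ or $0$. Since $U_S(T_\tau)$ vanishes at $a$, these terms are zero.

In every remaining term, the sets $\varphi^{-1}(L)$ with $L\in\tau$ are nonempty and proper, and form a laminar family. In particular $\varphi$ is not constant. A nonempty subset $K$ of a fiber is then proper, and can be added to the family without destroying laminarity. The rank bounds above give $\|c'\|,\|b\|=O(\|c\|)$.

It remains to show that $c'$ lies over $N$. Fix $\tau$, and let $T'$ be the sum of $T_\tau^\varphi(\pi)$ over all $\varphi$ with prescribed preimages of the members of $\tau$. Let $S$ be a minimal side of $\tau$, and $S'$ its prescribed preimage. By laminarity, each member of $\tau$ contains $S$ or is disjoint from it. So the restriction $\varphi\colon S'\to S$ ranges freely in this sum.

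Write $T_\tau=\sum_jA_j\otimes B_j$ with $A_j\in U_S(T_\tau)$. Summing over that restriction shows that $U_{S'}(T')$ is contained in the span of the $S'$-components of the $A_j(\pi)$, and hence in $N$. Every side contains a minimal side and $N$ is an ideal, so the same holds for all sides. ∎

### 5.2. Reducing the norm

**Lemma 5.2.** *Assume Theorem 2 for fewer than $k$ slots. If a cycle $c$ of dimension at least $0$ lies over an ideal $N$ with $s$ generators, then $c=c'+\partial b$ with $\|c'\|=O(s)$ and $\|b\|=O(\|c\|+s)$.*

*Proof.* Call a vertex $K$ *small* if $\operatorname{rk}_K(T_\tau)=O(s)$ for all $\tau\ni K$. Vertices of size $k-1$ are small, since $N$ contains at most $s$ independent linear forms. We make the other vertices small in order of increasing size. Along the way we enlarge $N$, keeping $O(s)$ generators and the property that $U_L(T_\tau)\subseteq N$ for $L\in\tau$. There are $O(1)$ steps, so constants may grow at each step.

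Let $K$ be the next vertex. For $\emptyset\ne S\subseteq K$, choose $W_S\subseteq M_S$ of dimension $O(s)$ containing the generators of $N$ in $M_S$. For $S\ne K$, require it also to contain $U_S(T_\tau)$ for all $\tau\ni S$. Put $R_S=W_S\otimes M_{K\setminus S}$. Let $D$ be the complex $C(\Delta(K),R)$, with its term in degree $-1$ replaced by $\sum_{\emptyset\ne S\subseteq K}R_S$.

We claim that the $W_S$ can be enlarged, keeping dimension $O(s)$, so that the resulting inclusion $\iota\colon D\to D'$ has rank $O(s)$ on homology. In degree $-1$ this is clear, as the homology is spanned by $W_K$.

In degree $j\ge0$, let $Z$ be the space of all cycles of $D$. Add a new slot $z$ with space $Z$. The inclusion of $Z$ in $D$ is then a single cycle on $\Delta(K\cup\{z\})$, of norm $O(s)$. Since $|K|+1<k$, it has a filling of norm $O(s)$.

Replace every vertex containing $z$ by its complement. This is a simplicial map that preserves ranks and fixes our cycle. So we may take the filling to be $K*e+f$, where $e$ and $f$ involve only proper subsets of $K$. Thus $\zeta=e(\zeta)+\partial f(\zeta)$ for all $\zeta\in Z$. The cycles $e(\zeta)$ span a space of dimension $O(s)$, by the rank bound at $K$. Adding to each $W_S$ the spaces $U_S$ of the coefficients of $e$ and $f$ on simplices containing $S$ proves the claim.

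A chain map of complexes of vector spaces is homotopic to one that factors through the induced map on homology. So
$$\iota=\iota'+\partial h+h\partial$$
for a chain map $\iota'$ of rank $O(s)$.

Write $c=K*c_1+c_2$, where neither $c_1$ nor $c_2$ involves $K$. The link of $K$ is the join of $\Delta(K)$ with a complex $\Delta'$, whose vertices strictly contain $K$ or are disjoint from it. The chain $c_1$ is a cycle in the tensor product of $D$ with the augmented chains on $\Delta'$ with coefficients in $M_{X\setminus K}$. Applying our maps to the first factor gives $c_1=\iota'c_1+\partial hc_1$. Replace $c$ by
$$c+\partial(K*hc_1)=K*\iota'c_1+hc_1+c_2.$$

The vertex $K$ is now small, and its subsets remain small. Each new coefficient is a sum of $O(1)$ old ones, with linear maps applied to the factor $M_K$. So ranks at vertices of $\Delta'$ grow by at most a constant factor, and $\|K*hc_1\|=O(\|c\|+s)$.

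Finally, add the enlarged spaces $W_S$ to $N$. The condition $U_L(T_\tau)\subseteq N$ is preserved when $L$ is disjoint from $K$. It holds for the other vertices of the new terms because their first factor lies in $D'$. ∎

### 5.3. Proof of Theorem 2

Choose $\varepsilon$ small in terms of $k$, and suppose first that $|\mathbb F|\ge q_0(k,\varepsilon)$. Lemmas 5.1 and 5.2 give $c=c'+\partial b$ with $\|c'\|\le\|c\|/2$ and $\|b\|=O(\|c\|)$. Iterate until the remainder is zero, and sum the geometric series.

For a smaller field, fill $c$ over an extension of degree $\ell=O(1)$ that has at least $q_0$ elements. Apply an $\mathbb F$-linear retraction onto $\mathbb F$ to all coefficients. This commutes with $\partial$, fixes $c$, and multiplies matrix ranks by at most $\ell$. ∎

## 6. Symmetric Tensors have Symmetric Decompositions

### 6.1. A criterion for lifting invariants

Let $G$ be a finite $p$-group. The *Brauer quotient* [Bro85] of an $\mathbb F_pG$-module $N$ is
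$$N(G)=N^G\Big/\sum_{H<G}\operatorname{Tr}_H^GN^H,$$
where the sum is over proper subgroups and $\operatorname{Tr}_H^Gv=\sum_{g\in G/H}gv$. A *permutation module* is a module, of any dimension, with a basis permuted by $G$. The fixed basis vectors then give a basis of $N(G)$. Call $N$ *locally permutation* if every finite subset lies in a permutation submodule.

Put $d(G)=\dim\operatorname{Hom}(G,\mathbb F_p)$. The Frattini subgroup $\Phi(G)$ has index $p^{d(G)}$.

Testing complexes of permutation modules on Brauer quotients is a standard form of Smith theory; see [Bou98]. We need a version in which the quotients are allowed some homology.

**Proposition 6.1.** *Let $0\to C_\ell\to\dots\to C_0\to R\to0$ be an exact sequence of $\mathbb F_pG$-modules, with each $C_j$ locally permutation. Suppose that $H_j(C(P))=0$ for every nontrivial subgroup $P\le G$ and every $j\ge d(P)$. Then the sequence remains exact on taking $G$-invariants.*

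**Lemma 6.2.** *For $G\ne1$ and $s\ge1$, there is a bounded complex $L=(L^0\to L^1\to\cdots)$ of finite-dimensional permutation modules such that:*

1. *$L^0=\mathbb F_p$, and $G$ fixes no basis vector of $L^i$ for $i>0$;*
2. *$L^Q$ is exact in degrees at most $s$ for every proper subgroup $Q$;*
3. *$L^G$ is exact in degrees at most $d(G)$.*

*Proof.* For a nonzero homomorphism $\lambda\colon G\to\mathbb F_p$ with kernel $H$, choose a generator $g$ of $G/H$ and put
$$L_\lambda=\Big(\mathbb F_p\xrightarrow{1+g+\dots+g^{p-1}}\mathbb F_p[G/H]\xrightarrow{1-g}\mathbb F_p[G/H]\Big).$$
Let $L$ be the tensor product of $s$ copies of each $L_\lambda$. Property 1 is clear. A proper subgroup $Q$ lies in some $\ker\lambda$, and over $Q$ this $L_\lambda$ is homotopy equivalent to $\mathbb F_p$ in degree two. So over $Q$ the complex $L$ is homotopy equivalent to one starting in degree $2s$, which proves Property 2.

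For Property 3, we prove the following by induction on $m\ge1$. If the restrictions of $\lambda_1,\dots,\lambda_m$ to a subgroup $Q$ span a space of dimension $n$, then $(L_{\lambda_1}\otimes\dots\otimes L_{\lambda_m})^Q$ is exact in degrees at most $n$.

For $n=0$, the first differential is injective. For $m=n$, the group $Q$ surjects onto $\mathbb F_p^n$. The invariants are then the tensor product of the complexes $L_{\lambda_i}^G$, with cohomology only in degree $2n$.

If $m>n\ge1$, we may assume that the restriction of $\lambda_m$ lies in the span of the others. Let $L'$ be the product of the other factors, and put $H=\ker\lambda_m$. Our complex is filtered by $(L')^Q$ and by copies of $(L')^{Q\cap H}$ shifted up by one or two degrees. By induction, the former is exact through degree $n$, and the latter through degree $n-1$ before shifting. ∎

*Proof of Proposition 6.1.* We induct on $|G|$, the trivial group being clear. Take $L$ from Lemma 6.2 with $s=\ell+1$. For $i\le s$ there is a natural map
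$$H^i(L^G)\otimes N(G)\longrightarrow H^i\big((L\otimes N)^G\big).$$
It is well defined by Property 2: if $z=dy$ with $z$ fixed by $G$ and $y$ fixed by $H$, then $z\otimes\operatorname{Tr}_H^Gv=d\operatorname{Tr}_H^G(y\otimes v)$. It is an isomorphism for $N=\mathbb F_p$, and both sides vanish for $N=\mathbb F_p[G/H]$ with $H$ proper. Hence it is an isomorphism for every locally permutation module.

Put $C_{-1}=R$, and consider the double complex $(L^i\otimes C_j)^G$, with total degree $i-j$. Take cohomology first in $i$ and then in $j$.

For $j\ge0$ and $i\le s$, the rows contribute $H^i(L^G)\otimes H_j(C(G))$. This vanishes unless $i\ge d(G)+1$ and $j\le d(G)-1$, so it lies in total degree at least two. The same is true of the terms with $i>s$. The row $j=-1$ is exact for $i\le1$, because $0\to L^0\to L^1\to L^2$ is exact and taking invariants is left exact. Thus the total complex is exact in degrees at most one.

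On the other hand, each column with $i>0$ is a direct sum of complexes of invariants under proper subgroups. These columns are exact by induction. So the column $i=0$ has the same cohomology as the total complex. It lies in total degrees at most one, and is therefore exact. ∎

### 6.2. Brauer quotients of low-rank tensors

To turn bounds into vector spaces, fix $p$, a sequence of spaces $V^{(n)}=\mathbb F_p^{m_n}$, and integers $r_n\ge1$. Let $\mathbf M_X$ be the space of sequences $(T_n)$, where $T_n$ is a tensor with slots $X$, all carrying the space $V^{(n)}$. Let $\mathbf R_K$ consist of the sequences for which $\operatorname{rk}_K(T_n)/r_n$ is bounded. In particular $\mathbf R_X=\mathbf M_X$.

Put $\mathbf R(X)=\sum_{\emptyset\ne K\subsetneq X}\mathbf R_K$. By Theorem 2, the only homology of $C(\Delta(X),\mathbf R)$ is $\mathbf M_X/\mathbf R(X)$, in degree $-1$.

Take $X=[k]$, and let $C$ be the barycentric version of this complex, without the augmentation. It is a resolution of $\mathbf R(X)$ by $S_k$-modules.

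Let $P\le S_k$ be a $p$-group. Write $\bar X=X/P$, let $\bar K$ be the image of $K$ in $\bar X$, and let $P_K$ be the setwise stabilizer of $K$. The group $P$ permutes the monomial basis of $M_X$, and the fixed monomials correspond to the monomials of $M_{\bar X}$. Keeping only their coefficients defines a map $T\mapsto\bar T$, which identifies $M_X(P)$ with $M_{\bar X}$.

**Lemma 6.3.** *If $\tau$ is a $P$-invariant simplex, then $\mathbf R_\tau$ is a locally permutation $P$-module, and $T\mapsto\bar T$ induces an isomorphism*
$$\mathbf R_\tau(P)\cong\bigcap_{K\in\tau}\mathbf R_{\bar K}\subseteq\mathbf M_{\bar X}.$$

*Proof.* We work with one index $n$ at a time. Regard $\tau\cup\{X\}$ as a tree under inclusion.

Any subspace $U$ of a permutation module $\bigoplus_HE_H\otimes\mathbb F_p[P/H]$ lies in a direct summand of dimension $O(\dim U)$ that is itself a permutation module. To see this, replace each $E_H$ by the span of the components of $U$.

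Given a finite $P$-invariant set of tensors, let $U_K$ be the sum of their spaces $U_K(T)$. Working up from the leaves, we choose permutation summands $N_K$ of the $P_K$-modules $M_K$, with $U_K\subseteq N_K$ and $N_{gK}=gN_K$. Suppose that $K$ has children $K_1,\dots,K_b$ and remaining slots $K_0$. Then $U_K$ lies in the permutation summand
$$N_{K_1}\otimes\dots\otimes N_{K_b}\otimes M_{K_0}.$$
For $K\in\tau$, take $N_K$ to be a summand of this, of dimension $O(\dim U_K)$. For $K=X$, take all of it.

The module $N_X$ contains the given tensors, and each $T\in N_X$ has $U_K(T)\subseteq N_K$. A product of permutation modules is a permutation module, since there are finitely many orbit types. Hence $\mathbf R_\tau$ is locally permutation. Since $N_X$ is a summand of $M_X$, the map on Brauer quotients is injective.

To find its image, note that the translates of $K\in\tau$ are disjoint, so $\bar K=K/P_K$. For $u\in M_K^{P_K}$ we have
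$$\overline{\textstyle\bigotimes_{g\in P/P_K}gu}=\bar u,\tag{2}$$
because each coefficient on the left is the corresponding coefficient on the right raised to a power of $p$.

Apply the construction above to the single orbit of $K$. The fixed basis vectors of $N_X$ are products of a monomial with $\bigotimes_ggu$, where $u$ is a fixed basis vector of $N_K$. So for invariant $T$, (2) gives $\operatorname{rk}_{\bar K}\bar T=O(\operatorname{rk}_KT)$.

Conversely, let $T'\in M_{\bar X}$ and put $U'_K=U_{\bar K}(T')$. Working up from the leaves, we define linear maps $\lambda_K\colon U_K'\to M_K^{P_K}$ with $\overline{\lambda_K(u)}=u$ and $\lambda_{gK}=g\lambda_K$. If $K_1,\dots,K_b$ now represent the $P_K$-orbits of children of $K$, then
$$U_K'\subseteq U'_{K_1}\otimes\dots\otimes U'_{K_b}\otimes M_{\bar K_0}.$$
Send each member $u$ of a basis of $U'_{K_i}$ to $\bigotimes_{g\in P_K/P_{K_i}}g\lambda_{K_i}(u)$. Send each monomial of $M_{\bar K_0}$ to the corresponding fixed monomial, and extend multilinearly. By (2), this defines $\lambda_K$.

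The tensor $T=\lambda_X(T')$ is invariant, and satisfies $\bar T=T'$ and $\operatorname{rk}_KT\le\operatorname{rk}_{\bar K}T'$ for all $K\in\tau$. ∎

**Lemma 6.4.** *If $P\ne1$, then $H_j(C(P))=0$ for $j\ge d(P)$.*

*Proof.* Let $\Delta_P$ be the complex whose vertices are the laminar $P$-orbits of nonempty proper subsets of $X$, and whose simplices are the sets of orbits with laminar union. Give the orbit of $K$ the coefficient space $\mathbf R_{\bar K}$. Only $P$-fixed flags contribute to $C(P)$. So by Lemma 6.3, $C(P)$ is the barycentric version of $C(\Delta_P,\mathbf R)$, without the augmentation.

Call the orbit of $K$ *covering* if $\bar K=\bar X$. A covering orbit is a partition of $X$ whose blocks are permuted transitively. These vertices span a subcomplex $\Sigma$, the order complex of such partitions under refinement. Put $E=\mathbf M_{\bar X}/\mathbf R(\bar X)$. We claim that
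$$H_j\big(C(\Delta_P,\mathbf R)\big)\cong\widetilde H_j(\Sigma;E).\tag{3}$$
The map discards simplices with a noncovering vertex and reduces the other coefficients modulo $\mathbf R(\bar X)$.

Filter by the number of covering vertices. It then suffices to fix a possibly empty simplex $\sigma$ of $\Sigma$, and to show that the complex on the noncovering vertices compatible with $\sigma$ has homology only in degree $-1$, equal to $E$.

Let $\mathcal B$ be the finest partition in $\sigma$, or $\{X\}$ if $\sigma$ is empty. The vertices in question are the noncovering orbits whose members lie inside blocks of $\mathcal B$. For a member $K$ inside a block $B$, put $K^+=P_BK$. This is the intersection of $B$ with the preimage of $\bar K$. Call the orbit *saturated* if $K^+=K$. The saturated vertices span a copy of $\Delta(\bar X)$, which has the required homology by Theorem 2.

Now filter by the number of unsaturated vertices. Fix a nonempty simplex $\sigma'$ of unsaturated vertices, and let $K$ be a largest set occurring in it. The set $K^+$ is a union of at least two disjoint translates of $K$.

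Any set occurring in $\sigma'$ that meets $K^+$ lies in one of these translates, by maximality. Any saturated set that is compatible with $\sigma'$ and meets $K^+$ meets all the translates, and so contains $K^+$. Thus the orbit of $K^+$ is a cone point for the graded piece belonging to $\sigma'$. It has the same coefficient space as the orbit of $K$, so this piece is exact. This proves (3).

Finally, replace each covering orbit, with block $B$, by the orbit of $\Phi(P)B$. The new block has stabilizer $\Phi(P)P_B$, which is proper because $P_B$ is. This map of $\Sigma$ preserves order and coarsens each partition, so it is homotopic to the identity. The partitions in its image have $p^i$ blocks with $1\le i\le d(P)$, so the image has dimension less than $d(P)$. The lemma now follows from (3). ∎

### 6.3. Proof of Theorem 3

For $p>k$, average a shortest decomposition over $S_k$. This leaves finitely many primes, and we fix one of them.

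Suppose that the theorem fails. Choose symmetric tensors $T_n$ of partition rank $r_n\ge1$ that require more than $nr_n$ products. Then $T=(T_n)$ is an invariant element of $\mathbf R(X)$.

Let $G$ be a Sylow $p$-subgroup of $S_k$. Each $C_j$ is a finite sum of modules induced from the $\mathbf R_\tau$, so it is locally permutation by Lemma 6.3. By Lemma 6.4 and Proposition 6.1, $T$ lifts to $C_0^G$. Averaging over $S_k/G$ gives an $S_k$-invariant lift. That is,
$$T=\sum_\tau T_\tau,\qquad T_\tau\in\mathbf R_\tau,\qquad gT_\tau=T_{g\tau}.$$

From now on we omit $n$, and allow constants to depend on the sequence. Group the simplices $\tau$ according to their family $\mu$ of members of least size. This gives an equivariant decomposition $T=\sum_\mu T_\mu$. Each $\mu$ consists of $m$ disjoint sets of some size $e<k$, and $T_\mu$ has rank $O(r)$ at each of them.

Since $T_\mu$ is invariant under the stabilizer of $\mu$, the spaces $U_K(T_\mu)$ with $K\in\mu$ are copies of one space of symmetric $e$-tensors. Let $u_1,\dots,u_s$ be a basis of it, so $s=O(r)$. The coefficient of $u_{i_1}\otimes\dots\otimes u_{i_m}$ in $T_\mu$ is a symmetric tensor in the remaining slots, and depends only on the multiset of indices. So the sum of the $T_\mu$ of type $(e,m)$ is
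$$\sum_{\nu_1+\dots+\nu_s=m}\gamma_{\nu_1}(u_1)\cdots\gamma_{\nu_s}(u_s)F_\nu,\qquad F_\nu\in\Gamma.$$

The terms with at least two factors of positive order can be collected into at most $sm$ products, according to their first factor. The other terms are scalar multiples of $\gamma_m(u_i)$ with $m\ge2$.

If $m$ is not a power of $p$, then some $\binom mj$ with $0<j<m$ is a unit, so $\gamma_m(u_i)$ is a product. If $m$ is a power of $p$, then $\gamma_m(u_i)$ is a scalar multiple of $\gamma_p(\gamma_{m/p}(u_i))$. Finally, $\sum_ic_i\gamma_p(v_i)$ differs from $\gamma_p(\sum_ic_iv_i)$ by an element of the ideal generated by the $v_i$.

Thus $O(r_n)$ products suffice for $T_n$, a contradiction. ∎

**Corollary 6.5.** *Let $\beta\in\mathcal A$ be homogeneous of degree $e\ge2$. Then*
$$\beta=\sum_{i\le s}a_ib_i+\gamma(\alpha),\qquad s=O_e(\operatorname{PR}(\beta^\circ)),$$
*with all factors homogeneous of positive degree. The last term occurs only if $p\mid e$ and $e\ge2p$.*

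*Proof.* Apply Theorem 3 to $\beta^\circ$, and then apply $\rho$. If $e=p$, the factors in Theorem 3 have order less than $p$, so $\gamma_p(\alpha)$ lies in the image of $\mathcal A$. Its coefficient at $x_i^p/p!$ is the $p$th power of the coefficient of $x_i$ in $\alpha$, so $\alpha=0$. ∎

## 7. Proofs of Main Results

### 7.1. Nonclassical polynomials

The calculus in this subsection follows [TZ12]. Regard $\mathbb T=\mathbb Q_p/\mathbb Z_p$ as a subgroup of $\mathbb R/\mathbb Z$, and put $\chi(\theta)=e^{2\pi i\theta}$.

Let $x_i\colon\mathbb F_p^n\to\mathbb Z_p$ now denote the Teichmüller lift of the $i$th coordinate, so that $x_i^p=x_i$. The reduced monomials form a basis of the $\mathbb Z_p$-valued functions. Hence every $F\colon\mathbb F_p^n\to\mathbb T$ is uniquely a sum $\sum c_mx^m$ with $c_m\in\mathbb T$. If $c_m$ has order $p^{j+1}$, we say that its term has *depth* $j$ and *degree* $|m|+j(p-1)$.

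The *position* of a nonconstant $F$ is the lexicographically largest pair (degree, depth) among its nonconstant terms. Constants have the lowest position. If $F$ has position $(D,j)$, put $e=D-j(p-1)$ and define its *leading form* by
$$\beta=\sum_{|m|=e}(p^{j+1}c_m\bmod p)\,x^m\in\mathcal A.$$

**Lemma 7.1.** *In this notation, $\Delta_{h_1}\cdots\Delta_{h_D}F=T(h_1,\dots,h_D)/p$ for a $D$-tensor $T$, and*
$$\beta^\circ(h,y_2,\dots,y_e)=(-1)^j\,T(h,\dots,h,y_2,\dots,y_e).$$
*In particular, $F$ is a nonclassical polynomial of degree exactly $D$.*

*Proof.* Remove the constant term of $F$. Let $\mathcal F_D$ be the group of functions all of whose terms, including the constant one, have degree at most $D$. Then $p\mathcal F_D\subseteq\mathcal F_{D-p+1}$.

Translation replaces $x_i$ by $x_i+c+pg(x_i)$, with $c\in\mathbb Z_p$ and $\deg g\le p-1$. Hence $\Delta_h\mathcal F_D\subseteq\mathcal F_{D-1}$. Since $\mathcal F_0$ consists of the constants killed by $p$, the first assertion follows.

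Expanding $(1+\Delta_h)^p=1$ gives $\Delta_h^pF\equiv-\Delta_h(pF)$ modulo $\mathcal F_{D-p-1}$. Apply this successively to $F,pF,\dots,p^{j-1}F$, and note that $p^jF\equiv\beta/p$ modulo $\mathcal F_{e-1}$. This gives the formula, and $T\neq0$ because $\beta^\circ\ne0$. ∎

Fix $k\ge2$. Let $\mathcal W$ be the group of functions whose terms of depth $j$ satisfy $p^j|m|\le k$. Its members have degree at most $k$. For $F\in\mathcal W$ and $p^j\mid k$, define
$$\omega_j(F)=\sum_{|m|=k/p^j}(p^{j+1}c_m\bmod p)\,x^m\in\mathcal A,\qquad \Omega(F)=\sum_{p^j\mid k}\gamma^j(\omega_j(F)),$$
where $\gamma^j$ is the $j$th iterate of $\gamma$. If $P$ is a polynomial of degree $k$, then $\Omega(P/p)$ is its top-degree part. The maps $\omega_j$ are additive, so (1) gives
$$\operatorname{rk}\big(\Omega(F+F')-\Omega(F)-\Omega(F')\big)=O(1).\tag{4}$$

### 7.2. Lowering the position

**Lemma 7.2.** *Let $F$ have position $(D,j)$ with $2\le D\le k$, and suppose that $\|\chi(F)\|_{U^D}\ge p^{-t}$, where $t\ge1$. Then there are $\mathbb T$-valued functions $G$ and $L_1,\dots,L_s$, with $s=O(t)$, such that:*

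1. *$F-G$ has lower position than $F$;*
2. *$G$ is a function of the $L_i$, which have degree less than $D$ and satisfy $p^{j+1}L_i=0$;*
3. *if $F\in\mathcal W$, then $G$ and the $L_i$ lie in $\mathcal W$, every $\omega_\ell(L_i)$ is zero, and $\operatorname{rk}\Omega(G)=O(t)$.*

*Proof.* Let $\beta$, $e$ and $T$ be as in Lemma 7.1. A tilde denotes a homogeneous reduced lift with coefficients in $\mathbb Z_p$, regarded as a function. By Fermat's little theorem, for homogeneous $\alpha\in\mathcal A$ of positive degree we have
$$\tilde\alpha^p=\tilde\alpha+p!\,C_\alpha.\tag{5}$$
Here $C_\alpha$ has coefficients in $\mathbb Z_p$ and degree at most $p\deg\alpha$, and its part of that degree reduces to $\gamma(\alpha)$.

*Case $e\ge2$.* Since $\|\chi(F)\|_{U^D}^{2^D}=p^{-\operatorname{AR}(T)}$, Theorem 2.1 gives $\operatorname{PR}(T)=O(t)$. In a shortest decomposition, take the factors that omit the last slot and substitute $(h,\dots,h,y_2,\dots,y_{e-1})$. We obtain $O(t)$ polynomials of degree less than $D$ that vanish at the origin.

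By Warning's second theorem, a system of total degree $\delta$ that has a zero has a zero set of density at least $p^{-\delta}$. By Lemma 7.1, $\beta^\circ(h,y_2,\dots,y_{e-1},-)$ vanishes on our zero set. So $\operatorname{AR}(\beta^\circ)=O(t)$. Theorem 2.1 and Corollary 6.5 now give
$$\beta=\sum_{i\le O(t)}a_ib_i+\gamma(\alpha),$$
where $\alpha=0$ or $\deg\alpha=e/p\ge2$. Put
$$G=\frac1{p^{j+1}}\Big(\sum_i\tilde a_i\tilde b_i+\frac{\tilde\alpha^p}{p!}\Big)=\frac1{p^{j+1}}\Big(\sum_i\tilde a_i\tilde b_i+C_\alpha\Big)+\frac{\tilde\alpha}{p!\,p^{j+1}}.$$
Let the $L_i$ be the functions $\tilde a_i/p^{j+1}$, $\tilde b_i/p^{j+1}$ and $\tilde\alpha/p^{j+1}$.

Property 2 holds because $\tilde\alpha\bmod p^{j+1}$ determines $\tilde\alpha^p\bmod p^{j+2}$. The first summand on the right has the same position and leading form as $F$. The second, if present, has degree $e/p+(j+1)(p-1)$, which is less than $D$ because $e>p$. This proves Property 1.

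If $F\in\mathcal W$, then $p^je\le k$. This gives the assertions about the $L_i$ in Property 3, and shows that $G\in\mathcal W$. If $p^je<k$, every $\omega_\ell(G)$ vanishes. If $p^je=k$, the only components that can be nonzero are $\omega_j(G)=\beta$ and $\omega_{j+1}(G)=-\alpha$, where we use $(p-1)!\equiv-1\pmod p$. Then
$$\Omega(G)=\gamma^j\Big(\sum_ia_ib_i+\gamma(\alpha)\Big)-\gamma^{j+1}(\alpha),$$
which has rank $O(t)$ by (1).

*Case $e=1$.* Here $j\ge1$. Put $L_1=\tilde\beta/p^j$ and
$$G=\frac{\tilde\beta^p}{p^{j+1}}=\frac{\tilde\beta}{p^{j+1}}+\frac{(p-1)!\,C_\beta}{p^j}.$$
As before, $G$ is a function of $L_1$. The last summand has degree at most $D$ and depth less than $j$, so Properties 1 and 2 hold.

If $F\in\mathcal W$, then $p^j\le k$. So $G,L_1\in\mathcal W$ and every $\omega_\ell(L_1)$ vanishes. If $p^j<k$, every $\omega_\ell(G)$ vanishes. If $p^j=k$, the only components that can be nonzero are $\omega_j(G)=\beta$ and $\omega_{j-1}(G)=-\gamma(\beta)$. In both cases $\Omega(G)=0$. ∎

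By Property 2 and Fourier inversion on $(\mathbb Z/p^{j+1})^s$,
$$\chi(G)=\sum_Lc_L\,\chi(L),\qquad|c_L|\le1,\tag{6}$$
where $L$ ranges over $p^{O(t)}$ integer combinations of the $L_i$.

### 7.3. Proof of Theorem 1

We show by induction on position that if $F\in\mathcal W$ and $|\mathbb E\chi(F)|\ge p^{-t}$ with $t\ge1$, then $\operatorname{rk}\Omega(F)=O(t)$. There are $O(1)$ positions, so the constant may grow at each step.

If $F$ is constant, then $\Omega(F)=0$. Degree one is impossible, since then $\mathbb E\chi(F)=0$. Otherwise $F$ has degree $D\ge2$, and $\|\chi(F)\|_{U^D}\ge|\mathbb E\chi(F)|$, so Lemma 7.2 applies.

By (6), there is an $L$ for which $F'=F-G+L$ satisfies $|\mathbb E\chi(F')|\ge p^{-O(t)}$. This function lies in $\mathcal W$ and has lower position than $F$, so $\operatorname{rk}\Omega(F')=O(t)$. Property 3 and (4) give $\operatorname{rk}\Omega(F)=O(t)$, which completes the induction.

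Taking $F=P/p$ and $t=\log_p(1/\operatorname{bias}(P))$, we get $\operatorname{rk}(P)=O(t+1)$. Finally $P^\circ\ne0$, so
$$1\le\operatorname{PR}(P^\circ)=O(\operatorname{AR}(P^\circ))=O(t),$$
and hence $\operatorname{rk}(P)=O(t)$. ∎

### 7.4. Proof of Corollary 1.1

Fourier inversion gives
$$\big|\Pr[P(x)=y]-p^{-m}\big|\le\max_{a\ne0}\operatorname{bias}(a\cdot P).$$
If some $a\cdot P$ is constant, then $r=0$ and there is nothing to prove. Combinations of degree one have bias zero, and Theorem 1 bounds the others. ∎

### 7.5. Proof of Corollary 1.2

Subtracting a polynomial of lower degree does not change the rank. So Theorem 1 gives $\operatorname{bias}(P-R)\le p^{-\Omega_k(\operatorname{rk}P)}$ whenever $\deg R<k$.

Suppose that $\chi(P/p)$ has correlation at least $p^{-t}$ with a $1$-bounded function of $Q_1,\dots,Q_s$. Expanding that function in characters gives a linear combination $R$ of the $Q_i$ with $\operatorname{bias}(P-R)\ge p^{-s-t}$. This proves the second assertion.

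Applying the same observation to $\chi(P/p)$ itself, which is a function of $2\operatorname{rk}(P)+1$ polynomials of lower degree, gives the lower bound in the first assertion. ∎

### 7.6. Proof of Corollary 1.3

Since $(1+\Delta_h)^p=1$, the operator $p\Delta_h$ is divisible by $\Delta_h^2$. Hence $p^k\Delta_hF=0$, and after subtracting a constant, $F$ takes values in $\mathbb T$. We may assume that $t\ge1$.

If $F$ has degree $k$, apply Lemma 7.2. Multiplication by a phase of degree less than $k$ preserves the $U^k$-norm. So (6) and the triangle inequality give $\|\chi(F-G)\|_{U^k}\ge p^{-O(t)}$, and we may repeat the argument with $F-G$.

After at most $k$ steps the degree falls below $k$. The original $F$ is then a function of the final remainder and of the $O(t)$ functions $L_i$ produced along the way. ∎
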